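\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbb Q}
\title{Complete Families of Non-Ordinary Abelian Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify the complete subvarieties of maximal dimension in the non-ordinary locus of the moduli space $\cA_3$ in odd characteristic. None of them has generic $p$-rank two. Each of them is ruled by Moret-Bailly lines, and together they cover the four-dimensional locus of $p$-rank at most one. In genus three, this replaces Oort's conjecture that the $p$-rank zero locus is the only complete subvariety of maximal dimension. The main tool is the Hodge index theorem, applied on covers which parametrize subgroups of order $p$.
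\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime, $k=\overline{\mathbb F}_p$, and $\cA_g$ is the moduli space of principally polarized abelian varieties of dimension $g$ over $k$. We fix a level structure of order $\geq3$ prime to $p$ and omit it from the notation. The closed locus where the $p$-rank is at most $f$ is denoted by $V_f$. It has pure codimension $g-f$ (cf.~\cite{NO}).

Van der Geer \cite{vdG} proved that a complete subvariety of $\cA_g$ has dimension at most $g(g-1)/2$. The bound is attained by $V_0$, which is complete by a theorem of Oort \cite{O1}. Over $\mathbb C$, on the other hand, Keel and Sadun \cite{KS} showed that it is not attained for $g\geq3$. This leads to the following

\medskip\noindent{\bf Question.} {\it Which complete subvarieties of $\cA_g$ have dimension $g(g-1)/2$?}

\medskip
Oort conjectured that for $g\geq3$ the only one is $V_0$ (cf.~\cite{EMO,O2}). We consider the first case, $g=3$, and answer the question for all subvarieties of the non-ordinary locus $V_2$. The main step is an analog of the Keel--Sadun theorem.

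\medskip\noindent{\bf Theorem I.} {\it There is no complete threefold in $\cA_3$ whose generic point has $p$-rank two.}

\medskip
The statement is sharp. In the Satake compactification, the boundary of $V_2$ has codimension three in the closure of $V_2$. Hence a general complete intersection surface in $V_2$ is complete.

In $p$-rank one the situation is different. Let $Z$ be the moduli space of polarized abelian threefolds $(B,\vartheta)$ with $\ker\vartheta\cong\alpha_p\times\alpha_p$. The subgroups $\alpha_p\subset\ker\vartheta$ form a projective line, and each quotient $B/\alpha_p$ is principally polarized. We call the resulting rational curve in $\cA_3$ a {\it Moret-Bailly line}, after the construction in genus two \cite{MB1}. For a subvariety $S\subset Z$, let $T(S)$ be the union of the lines attached to the points of $S$.

\medskip\noindent{\bf Theorem II.} {\it The complete threefolds in the non-ordinary locus of $\cA_3$ are exactly the varieties $T(S)$, where $S$ runs over the complete surfaces in $Z$.}

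\medskip\noindent{\bf Theorem III.} {\it The union of these threefolds is the fourfold $V_1$.}

\medskip
Thus $V_0$ is one of infinitely many complete threefolds, and Oort's conjecture does not hold in genus three. Theorem II lists all the exceptions in $V_2$. We do not treat threefolds which meet the ordinary locus, nor the prime $2$ (cf.~Sect.~\ref{further}).

\section{Preliminaries}\label{prelim}

Subvarieties are irreducible. We write classes of line bundles additively, and $\equiv$ denotes numerical equivalence. A superscript $(p)$ denotes pull-back by Frobenius.

\subsection{The Hodge bundle and what is known}\label{known}
Let $A$ be the universal abelian scheme over $\cA_3$. Let $E$ be its Hodge bundle, $\fl=E^\vee$ its Lie algebra, and $\lambda=c_1(E)$. The class $\lambda$ is ample \cite{MB2,FC}, and by \cite{vdG} we have, with rational coefficients,
\begin{equation}\label{chern}
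2c_2(E)=\lambda^2,\qquad c_3(E)=0.
\end{equation}

For any abelian scheme $B$ we call $-c_1(\on{Lie}B)$ its {\it Hodge class}. The dual $B^t$ has the same Hodge class, since $H^1_{dR}$ has trivial determinant. For polarizations of a fixed degree, Zarhin's construction $B\mapsto(B\times B^t)^4$ gives a finite morphism $z$ from the moduli space of polarized threefolds to $\cA_{24}$. Hence the Hodge class is ample on that moduli space too. In particular, its degree on a complete curve is non-negative, and is zero only if the family becomes constant on a finite cover.

Let $J\subset\on{Lie}B$ be a line subbundle stable under the $p$-th power map. It is the Lie algebra of a subgroup scheme $G_J$ of order $p$, whose co-Lie complex is $[J^{-p}\to J^{-1}]$. Therefore
\begin{equation}\label{quot}
\text{Hodge class of }B/G_J\;=\;\text{Hodge class of }B\;-\;(p-1)c_1(J).
\end{equation}

We use the Hodge index theorem on surfaces, and its consequence $(a^2b)^2\geq(a^3)(ab^2)$ for nef classes $a,b$ on a projective threefold.

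\subsection{The Hasse--Witt map}\label{HW}
The bundle $H=H^1_{dR}(A)$ is symplectic, $E\subset H$ is Lagrangian, and $H/E=\fl$. Frobenius gives an isomorphism $F$ from $\fl^{(p)}$ onto a second Lagrangian subbundle $D\subset H$. The composite
\[\varphi:\fl^{(p)}\stackrel{F}{\longrightarrow}D\longrightarrow H/E=\fl\]
is the $p$-th power map. Its stable rank is the $p$-rank, and its corank is the $a$-number. At every point,
\[F(\ker\varphi)=E\cap D=\text{the annihilator of }\on{im}\varphi.\]

There are finitely many points where $\varphi=0$, the {\it superspecial} points. Near such a point $D$ is the graph of a symmetric map $T:E\to E^\vee$. So $\varphi$ is the composite of an isomorphism $\fl^{(p)}\cong E$ with $T$.

\subsection{The space of subgroups $\alpha_p$}\label{flag}
Let $\cN$ be the reduced locus of lines $L\subset\fl$ with $\varphi(L^{(p)})=0$. It is proper over $V_2$, with fibers $\PP^{a-1}$. Set
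\[\xi=-c_1(L),\qquad \mu=\lambda+(p-1)\xi.\]
By (\ref{quot}), $\mu$ is the Hodge class of $A/G_L$, so it is nef. Since $\lambda+\epsilon\xi$ is ample for small $\epsilon>0$, the class $\lambda+\mu$ is ample on every complete subvariety of $\cN$.

The line subbundle $K=F(L^{(p)})\subset E$ has class $-p\xi$ and annihilates $\on{im}\varphi$. We obtain two sections:
\begin{itemize}
\item $h$, the pairing $K\otimes L\to\cO$, of class $(p+1)\xi$;
\item $v$, the determinant of $\varphi:\fl^{(p)}/L^{(p)}\to K^\perp$, of class $[v]=(p-1)\lambda-2p\xi$.
\end{itemize}
These are partial Hasse invariants, of the kind introduced on flag spaces by Ekedahl and van der Geer \cite{EG}. The section $v$ vanishes exactly where $a\geq2$. The product $hv$ vanishes exactly where the $p$-rank is at most one.

On the locus $h=0$ we have a flag $L\subset K^\perp\subset\fl$, whose graded pieces have classes $-\xi,-\mu,p\xi$. So (\ref{chern}) gives
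\begin{equation}\label{onh}
\mu^2+(p^2+1)\xi^2=0\quad\text{and}\quad\xi^2\mu=0\qquad\text{on }\{h=0\}.
\end{equation}

\subsection{The idea of the proof}
Suppose that $W$ is a complete threefold of generic $p$-rank two, lifted to $\cN$. The relations above show that the divisors of $h$ and $v$ are orthogonal with respect to $\lambda$, although a positive combination of them is $\lambda$. By the index theorem, one of the two has degree zero. If it is the divisor of $v$, we obtain a symmetric matrix over a local ring which cannot exist in odd characteristic.

If it is the divisor of $h$, then $L$ is a direct summand of $\fl$. A second use of the index theorem, on a further cover, shows that $G_L$ grows into a formal subgroup of dimension one along all of $W$. On the supersingular curve of $W$ this subgroup constrains the monodromy. The generic fiber then has more endomorphisms than a complete family of dimension three allows.

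\subsection{The organization of the paper}
Section~\ref{lines} deals with threefolds in $V_1$, and reduces Theorems II and III to Theorem I. Section~\ref{local} contains two local lemmas. Sections~\ref{index} and \ref{split} contain the two applications of the index theorem. The proof of Theorem I is completed in Section~\ref{mono}.

\section{Complete Threefolds of $p$-Rank at Most One}\label{lines}

To a point $(A,L)\in\cN$ we attach $B=(A/G_L)^t$, with the polarization
\[\vartheta:B\to A\to A/G_L=B^t\]
of degree $p^2$. Its Hodge class is $\mu$. The point $(A,L)$ is recovered from $(B,\vartheta)$ and the subgroup $\ker(B\to A)\cong\alpha_p$ of $\ker\vartheta$. Since $\ker\vartheta$ is self-dual of order $p^2$, we have $(B,\vartheta)\in Z$ exactly when $d\vartheta$ has rank one. In particular, $Z$ is closed in the moduli space of polarizations of degree $p^2$.

Conversely, let $\cP\to Z$ be the $\PP^1$-bundle of subgroups $G\cong\alpha_p$ of $\ker\vartheta$. Each $G$ is isotropic, so $A=B/G$ is principally polarized. Together with $L=\on{Lie}(\ker\vartheta/G)$ this gives a morphism $\cP\to\cN$. On a fiber of $\cP\to Z$ the degree of $\mu$ is $0$, and by (\ref{quot}) the degree of $\lambda$ is $p-1$. Hence $\xi$ has degree $-1$, and $h$ vanishes on $\cP$. So all Moret-Bailly lines lie in $V_1$.

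\begin{prop}\label{ruled}
The complete threefolds in $V_1$ are exactly the varieties $T(S)$ with $S\subset Z$ a complete surface.
\end{prop}

\begin{proof}
Let $W\subset V_1$ be a complete threefold. The section $h$ has a zero over each point of $W$. For $a=1$ this follows from $hv=0$, and for $a\geq2$ from the ampleness of $\xi$ on the fiber. So some complete threefold $\widetilde W\subset\{h=0\}$ maps onto $W$.

By (\ref{onh}), $\mu^3=0$ on $\widetilde W$. Therefore the map $(A,L)\mapsto(B,\vartheta)$ sends $\widetilde W$ onto a complete variety $S$ of dimension at most two. For each point of $S$, the group $\ker\vartheta$ then contains infinitely many subgroups $\alpha_p$. Thus $S\subset Z$, the fibers are the whole lines, and $W=T(S)$ with $\dim S=2$.

Conversely, let $S\subset Z$ be a complete surface, and $d=\mu^2\cdot S>0$. On $\cP|_S$ we have $\mu^3=0$ and $\xi\mu^2=-d$. By (\ref{onh}), $\xi^2\mu=0$ and $\xi^3=d/(p^2+1)$. Hence
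\[\lambda^3=\big(\mu-(p-1)\xi\big)^3=(p-1)\Big(3-\frac{(p-1)^2}{p^2+1}\Big)d>0,\]
and $T(S)$ has dimension three.
\end{proof}

\begin{prop}\label{cover}
Every point of $V_1$ lies on $T(S)$ for some complete surface $S\subset Z$.
\end{prop}

\begin{proof}
The points with $a=1$ are dense in $V_1$ \cite{NO}. Let $A$ be one of them, with its unique line $L$. The cokernel of $H^1_{dR}(A/G_L)\to H$ is the Dieudonn\'e module of $\alpha_p$. So the image of this map is the hyperplane $E+D$, and the image of $\on{Lie}B\to\fl$ is $\on{im}\varphi=K^\perp$. It contains $L$, because $h=0$. Thus $d\vartheta$ has rank one, and $A$ lies on a Moret-Bailly line.

The map $\cP\to V_1$ is proper, since good reduction is invariant under isogeny. It follows that every point of $V_1$ lies on a line over a component $Z_0$ of $Z$ with $\dim Z_0\geq3$.

We claim that the closure of $z(Z_0)$ in the Satake compactification of $\cA_{24}$ has only finitely many boundary points. For $B\in Z$ we have $a(B^t)=a(B)\geq2$. So the $p$-th power map has rank at most $8$ on the Lie algebra of $(B\times B^t)^4$, and on that of any semi-abelian limit. If the limit is not abelian, its torus has dimension at least $8$. Its abelian part then has zero $p$-th power map, that is, it is superspecial. This proves the claim.

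We now cut $z(Z_0)$ down to a surface by general hypersurfaces through a prescribed point. They miss the boundary, so the surface is complete.
\end{proof}

Theorems II and III follow from Theorem I and these two propositions.

\section{Two Lemmas on Symmetric Matrices}\label{local}

We write $\on{adj}T$ for the adjugate of a square matrix $T$.

\begin{lem}\label{three}
Let $(R,\mathfrak m)$ be a complete Noetherian local domain of dimension three and characteristic $p$. There is no symmetric $3\times3$ matrix $T$ over $R$ with $\det T=0$ whose $2\times2$ minors generate an $\mathfrak m$-primary ideal.
\end{lem}

\begin{proof}
Suppose $T$ exists. Let $R^+$ be the integral closure of $R$ in an algebraic closure of its fraction field. The matrix $\on{adj}T$ is symmetric of rank one, so it equals $ww^t$ for a vector $w=(w_1,w_2,w_3)^t$ over $R^+$. We have $Tw=0$, and the $w_i$ form a system of parameters of $R[w]$. By the theorem of Hochster and Huneke \cite{HH}, every system of parameters is a regular sequence on $R^+$. So the rows of $T$ are combinations of Koszul relations:
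\[T=M\Omega,\qquad \Omega=\begin{pmatrix}0&-w_3&w_2\\ w_3&0&-w_1\\ -w_2&w_1&0\end{pmatrix},\]
for a matrix $M=(m_{ij})$ over $R^+$. Since $\on{adj}\Omega=ww^t$, we get $ww^t=ww^t\on{adj}M$. Hence $w^t(\on{adj}M-1)=0$, and $\on{adj}M$ is the identity modulo $(w)$.

On the other hand, the equation $T_{12}=T_{21}$ reads
\[m_{13}w_1+m_{23}w_2-(m_{11}+m_{22})w_3=0,\]
and there are two similar equations. Therefore $m_{ij}$ and $m_{ii}+m_{jj}$ lie in $(w)$ for all $i\neq j$. As $p$ is odd, $M$ is zero modulo $(w)$. This is a contradiction.
\end{proof}

For a valuation $\nu$ and a vector or an ideal, we write $\nu(\cdot)$ for the least value of its entries or elements.

\begin{lem}\label{two}
Let $R$ be the local ring of a normal threefold at a closed point. Let $T=\left(\begin{smallmatrix}a&b\\ b&c\end{smallmatrix}\right)$, where $I=(a,b,c)$ is primary to the maximal ideal, and put $\delta=\det T$. Let $u\in R^2$, and let $0<\tau<1$ be rational. Assume that
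\[\on{ord}_P\big(\on{adj}(T)u\big)\geq\tau\on{ord}_P\delta\]
for all primes $P$ of height one. Then $\nu(u)>\tau\nu(I)$ for every local homomorphism from $R$ to a discrete valuation ring with $\nu(I)<\infty$.
\end{lem}

\begin{proof}
We may assume $u\neq0$. Let $r$ be the least value of $\on{ord}_S(u)/\on{ord}_S(I)$, where $S$ runs over the exceptional components of the normalized blow-up of $I$. Then $\nu(u)\geq r\nu(I)$ for all $\nu$, so it suffices to show that $r>\tau$.

Pass to a finite normal extension containing $N$-th roots of $a,b,c$ and $-\delta$, for a sufficiently divisible $N$. Choose a component $S$ on which the value $r$ is attained. The map $(a:b:c):S\to\PP^2$ is finite and surjective. Replace $S$ by a resolution, and let $\eta$ be the class of a line. The roots of $a,b,c$ define a line bundle $\eta/N$.

Taking leading terms, we view $T,\delta,u$ as sections on $S$ of degrees $\eta,2\eta,r\eta$. Both $\delta$ and $u$ are non-zero. By normality of the blow-up, $\on{adj}(T)u$ is divisible on $S$ by $\delta^\tau$.

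\smallskip\noindent{\it Case 1: $\tau<1/2$.} Let $B$ be the common divisor of the two entries of $u$. The class $M=r\eta-B$ is nef. Write $\on{div}\delta=C'+C''$, where $C''$ collects, with their multiplicities, the components along which $\on{ord}u\geq\tau\on{ord}\delta$. Thus $B\geq\tau C''$.

Along a component $C$ of $C'$, the vector $u$ divided by the equation of $B$ is a non-zero section of $M\otimes\ker\on{adj}T$. This kernel is the pull-back of a line bundle of degree $-1$ on the conic $ac=b^2$. So $M\cdot C\geq\frac12\eta\cdot C$, and $2M\eta\geq M C'\geq\frac12\eta C'$. Since $\eta(C'+C'')=2\eta^2>0$, we obtain
\[r\eta^2=M\eta+B\eta\;\geq\;\tfrac14\,\eta C'+\tau\,\eta C''\;>\;\tau\eta^2 .\]

\smallskip\noindent{\it Case 2: $\tau\geq1/2$.} Let $s^2=-\delta$ and write $\on{adj}(T)u=sy$. Then $y$ has degree $r\eta$, and $Ty=-su$. Put $\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. From $T\Omega=\Omega\on{adj}T$ we get
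\[(T-s\Omega)(y+\Omega u)=0,\qquad (T+s\Omega)(y-\Omega u)=0.\]
As $p$ is odd, one of the vectors $y\pm\Omega u$ is non-zero, and the corresponding matrix has rank exactly one at every point of $S$. Its kernel and image define a generically finite map $S\to\PP^1\times\PP^1$, with $\eta=\eta_1+\eta_2$. The kernel has class $-\eta_1$, so $r\eta-\eta_1$ is effective. Intersecting with $\eta_2$ gives $r\geq1>\tau$.
\end{proof}

\section{The Index Theorem on $\cN$}\label{index}

\noindent{\bf Definition.} A {\it split threefold} is a normal projective threefold $X$ with a morphism to $\cN$, such that $X\to\cA_3$ is finite, the generic $p$-rank is two, and $h$ vanishes nowhere on $X$.

\medskip
Any normal irreducible finite cover of a split threefold is again split.

\begin{prop}\label{dich}
If $\cA_3$ contains a complete threefold $W$ of generic $p$-rank two, then there exists a split threefold.
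\end{prop}

\begin{proof}
Let $X$ be the normalization of the component of the preimage of $W$ in $\cN$ which dominates $W$. Both $h$ and $v$ are non-zero on $X$.

The bundle $\fl\otimes L^{-1}$ has a nowhere vanishing section, so its third Chern class is zero. By (\ref{chern}), this says
\begin{equation}\label{first}
2\xi^3=2\lambda\xi^2-\lambda^2\xi .
\end{equation}
The first relation in (\ref{onh}), evaluated on $\on{div}h$, says
\[\lambda^2\xi+2(p-1)\lambda\xi^2+2(p^2-p+1)\xi^3=0.\]
Eliminating $\xi^3$, we find
\begin{equation}\label{orth}
2p\,\lambda\xi^2=(p-1)\lambda^2\xi,\qquad\text{that is,}\qquad\lambda\cdot\xi\cdot[v]=0.
\end{equation}
The index theorem for the nef classes $\lambda$ and $\mu$ gives $(\lambda^2\xi)^2\geq(\lambda^3)(\lambda\xi^2)$. By (\ref{orth}), this becomes
\[(\lambda^2\xi)\,(\lambda^2[v])\leq0 .\]
Both factors are non-negative, so one of them is zero.

Suppose $\lambda^2[v]=0$. Then $\lambda(\lambda+\mu)[v]=0$ by (\ref{orth}), so each component of $\on{div}v$ maps to a point of $W$. The fiber of $\cN$ over such a point has dimension two, so the point is superspecial. Moreover, $\on{div}v$ is not empty. Otherwise $\xi\equiv t\lambda$ with $t=(p-1)/2p$, and (\ref{first}) would give $2t^2-2t+1=0$, which has no real root.

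So $W$ has a superspecial point $x$ which is isolated in $W\cap\{a\geq2\}$. On a formal branch of $W$ at $x$, the matrix $T$ of Sect.~\ref{HW} contradicts Lemma~\ref{three}.

Therefore $\lambda^2\xi=0$. By (\ref{orth}) and (\ref{first}), also $\lambda\xi^2=\xi^3=0$. Then $(\lambda+\mu)^2\xi=0$, so $h$ has no zeros and $\xi\equiv0$. In particular $\lambda$ is ample on $X$, and $X$ is finite over $\cA_3$.
\end{proof}

\section{Split Threefolds}\label{split}

It remains to show that split threefolds do not exist. Let $X$ be one, and put $\fg=K^\perp$. Then $\fl=L\oplus\fg$, and
\[c_1(\fg)\equiv-\lambda,\qquad 2c_2(\fg)\equiv\lambda^2.\]
The map $\varphi$ kills $L^{(p)}$ and restricts to a generically bijective map $\varphi:\fg^{(p)}\to\fg$. Let $\delta$ be the determinant of this restriction. The divisor $\Sigma=\on{div}\delta\equiv(p-1)\lambda$ is ample, and its support is the locus of $p$-rank at most one.

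Near a superspecial point, the map $T$ of Sect.~\ref{HW} kills $K$. So, in suitable bases of $\fg^{(p)}$ and $\fg$, the map $\varphi$ is a symmetric $2\times2$ matrix as in Lemma~\ref{two}.

\subsection{The surfaces over $\Sigma$}
Let $\PP(\fg)$ be the bundle of lines $J\subset\fg$, and set
\[q=c_1(\fg/J),\qquad m=p\lambda+(p-1)q.\]
On the locus where $\varphi(J^{(p)})\subset J$, formula (\ref{quot}) shows that $m$ is numerically the Hodge class of $A/G_J$. So $m$ is nef there.

\begin{lem}\label{surf}
Let $Y$ be a normal projective surface with a finite map to $\PP(\fg)$, such that $\on{im}\varphi\subset J$ on $Y$.
\begin{enumerate}
\item[(a)] On $Y$ we have $mq=0$ and $m^2>0$.
\item[(b)] There is a section $v'$ of class $\equiv(p-1)\lambda-2q$ which vanishes exactly over the superspecial points. Its divisor is not empty.
\item[(c)] There is a section $h'$ of class $(p+1)q$, whose zeros away from $\on{div}v'$ are exactly the points of $p$-rank zero. Over a superspecial point $x$ it is the pull-back of a form with $p+1$ distinct zeros on $\PP(\fg_x)$.
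\end{enumerate}
\end{lem}

\begin{proof}
The line subbundle $Q=(L\oplus J)^\perp\subset E$ is dual to $\fg/J$. It annihilates $\on{im}\varphi$, so $K\oplus Q$ is a subbundle of both $E$ and $D$. Thus $\varphi$ induces a map of line bundles
\[v':\fl^{(p)}/F^{-1}(K\oplus Q)\longrightarrow J.\]
It has the stated class and the stated zeros.

Away from $\on{div}v'$ we have $J=\on{im}\varphi$, so $Y\to X$ is generically finite and $\lambda^2>0$. From $\lambda\cdot\on{div}v'=0$ and $c_2(\fg)=-q(\lambda+q)$ we get
\[\lambda q=\tfrac{p-1}{2}\,\lambda^2,\qquad q^2=-\tfrac p2\,\lambda^2 .\]
Hence $mq=0$, $m^2=p\,m\lambda>0$, and $q\cdot\on{div}v'>0$. This proves (a) and (b).

Define $h'$ as the composite of $F^{-1}:Q\to\fl^{(p)}$ with the projection to $(\fl/(L\oplus J))^{(p)}$. Away from $\on{div}v'$, the kernel of $\varphi$ on $\fl^{(p)}$ is $L^{(p)}\oplus F^{-1}Q$. So there $h'=0$ exactly when $\varphi(J^{(p)})=0$, that is, when the $p$-rank is zero.

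At a superspecial point $E_x=D_x$, and $\beta(e,e')=\langle F^{-1}e,e'^{(p)}\rangle$ is a non-degenerate form on $E_x=K\oplus L^\perp$. It vanishes on $K\times L^\perp$, so it is non-degenerate on the plane $L^\perp$. Now $h'$ is $\beta(e,e)$ for $e\in Q\subset L^\perp$. This is a binary form $\sum\beta_{ij}x_ix_j^p$ with $\det(\beta_{ij})\neq0$. Its partial derivatives have no common zero, so its $p+1$ zeros are distinct.
\end{proof}

For each component $\Sigma_i$ of $\Sigma$, let $Y_i$ be the normalized closure of the rational section $J=\on{im}\varphi$ over $\Sigma_i$. By (b) and (c), $h'$ is not identically zero on $Y_i$. So the generic point of $\Sigma_i$ has $p$-rank one.

\begin{prop}\label{curve}
The $p$-rank zero locus $\Gamma\subset X$ is a connected curve of supersingular points. Over a finite cover of each component of $\Gamma$, the family $A$ admits an isogeny of $p$-power degree to a constant family.
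\end{prop}

\begin{proof}
By Lemma~\ref{surf}, $\Gamma\cap\Sigma_i$ is the image of $\on{div}h'\subset Y_i$. It is also the image of the divisor
\[2\on{div}h'+(p+1)\on{div}v'\equiv(p^2-1)\lambda .\]
This divisor is nef and big, so it is connected, and its image meets every curve in $\Sigma_i$. A general hyperplane section of $\Sigma$ is connected, being an ample divisor on an irreducible surface. So any two components of $\Sigma$ are joined by a chain of components meeting along curves. Hence $\Gamma$ is connected.

Since $mq=0$ and $m$ is nef, each component of $\on{div}h'$ has $m$-degree zero. On a finite cover of it, $A/G_J$ is constant. Finally, $\Gamma$ contains a superspecial point, so all of its points are supersingular.
\end{proof}

\subsection{A splitting theorem}

\begin{prop}\label{key}
Let $\fb$ be a vector bundle on $X$ which contains $\fg$ as a subbundle, with $N=\fb/\fg$ a numerically trivial line bundle. If $\psi:\fb^{(p)}\to\fg$ extends $\varphi$, then $\fb^{(p)}=\fg^{(p)}\oplus\ker\psi$.
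\end{prop}

\begin{proof}
We must show that the rational map $\varphi^{-1}\psi$ is regular. The map $\psi$ induces $u:N^{p}\to\on{coker}\varphi$. Locally we represent $u$ by a section of $\fg$.

At the generic point of $\Sigma_i$ the map $\varphi$ has corank one, so $\on{coker}\varphi\cong\cO/\delta$. Let $\tau_i\on{ord}_{\Sigma_i}\delta$ be the order of $u$ in this module, with $\tau_i=1$ if $u=0$ there. If all $\tau_i=1$, we are done, because $X$ is normal. Suppose instead that the least value $\tau=\tau_i$ is smaller than $1$.

\smallskip\noindent{\it Step 1: $\tau>0$.} If $\tau=0$, then $u$ gives a non-zero section of $(\fg/J)\otimes N^{-p}$ on $Y_i$. The divisor $(p+1)\on{div}u-\on{div}h'$ is numerically trivial. By Lemma~\ref{surf}(a), it is supported on curves orthogonal to the nef and big class $m$. The index theorem, applied on a resolution of $Y_i$, shows that it is zero. So $u$ and $h'$ have the same zeros.

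Now take a component of $\on{div}v'$. It covers a fiber $\PP(\fg_x)$, and on it $u$ is the image in $\fg_x/J$ of a fixed vector of $\fg_x$. This vanishes at one point of $\PP(\fg_x)$ or at all of them, whereas $h'$ vanishes at exactly $p+1$. Hence $\tau>0$.

\smallskip\noindent{\it Step 2: a cover of $X$.} The lines $J$ with $\varphi(J^{(p)})\subset J$ form a divisor in $\PP(\fg)$. It is finite over $X$ away from the superspecial points. Let $X_1$ be a component which contains the image of $Y_i$. On $X_1$ the map $\varphi$ induces maps $\delta_1$ on $J$ and $\delta_2$ on $\fg/J$, with $\delta=\delta_1\delta_2$. The image $u_2$ of $u$ in $\fg/J$ is well defined modulo $\delta_2$. Thus $\mathfrak c=(u_2,\delta_2)$ is a well-defined ideal sheaf.

Choose a smooth projective alteration $X_2\to X_1$ on which $\mathfrak c=\cO(-C)$ is invertible \cite{dJ}. Let $X_2\to X'\to X_1$ be the Stein factorization. On $X_2$ write
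\[\Delta=\on{div}\delta_2=C+R,\qquad\Delta\equiv-(p-1)q .\]
Lemma~\ref{surf} applies to the normalization of every component of $\on{div}\delta_2$ on $X'$. By the projection formula, $mq$ vanishes on every component of $\Delta$.

The section $u_2$, divided by the equation of $C$, trivializes $(\fg/J)\otimes N^{-p}(-C)$ on $R$. Hence $mCR=mqR=0$. Since also $m\Delta R=0$, we get $mR^2=0$.

Write $\Delta=\sum\Delta_j$, where the $\Delta_j$ are multiples of distinct prime divisors, and $R=\sum r_j\Delta_j$. As in Zariski's lemma on fibers of a surface, the equalities $m\Delta\Delta_j=0$ give
\[0=-2\,mR^2=\sum_{j,j'}(r_j-r_{j'})^2\,m\Delta_j\Delta_{j'} .\]
No term is negative. So $r_j=r_{j'}$ whenever $\Delta_j\cap\Delta_{j'}$ contains a curve of positive $m$-degree.

\smallskip\noindent{\it Step 3: the ideal $\mathfrak c$ over a superspecial point.} Let $Y'\subset X'$ be a surface lying over the image of $Y_i$. Its generic point has $p$-rank one, so $\delta_1$ is a unit there. Hence the strict transform of $Y'$ has $r_j=1-\tau$.

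By Lemma~\ref{surf}(b), $Y'$ contains a curve $f$ which covers the fiber $\PP(\fg_x)$ over a superspecial point $x$. Note that $m\cdot f>0$. Let $\zeta$ be the generic point of $f$. The fiber of $X_2$ over $\zeta$ is connected and lies in $\Delta$. If two of the $\Delta_j$ meet at a point of this fiber, they meet along a curve which covers $f$. By Step 2, all $\Delta_j$ which meet the fiber have $r_j=1-\tau$. In other words, $C=\tau\Delta$ near the fiber.

Every local homomorphism from $\cO_{X',\zeta}$ to a discrete valuation ring lifts to $X_2$ after an extension. So it satisfies $\nu(\mathfrak c)=\tau\nu(\delta_2)$. Since $\tau<1$, this means
\begin{equation}\label{val}
\nu(u_2)=\tau\,\nu(\delta_2)\qquad\text{whenever }\nu(\delta_2)<\infty .
\end{equation}

\smallskip\noindent{\it Step 4: the contradiction.} The section $\delta_1$ vanishes on $f$. Let $Y''$ be a component of $\on{div}\delta_1$ through $f$, and let $\nu$ be the order along a curve over $f$ on the normalization of $Y''$. On $Y''$ we have $\varphi(J^{(p)})=0$. So the line subbundle $K_1=F(J^{(p)})\subset E$ annihilates $\on{im}\varphi$.

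The form $\langle Fy^{(p)},y'\rangle$ on $\fl_x$ is non-degenerate and vanishes on $L\times\fg_x$. It is therefore non-degenerate on $\fg_x$, and $K_1$ pairs non-trivially with $J$ at $\zeta$. Near $\zeta$ on $Y''$ we thus have $\fg=J\oplus(K_1^\perp\cap\fg)$. The map $\varphi$ kills $J^{(p)}$ and has its image in the second summand. So the ideal $I$ of entries of $\varphi$ is generated there by $\delta_2$. It is not zero, because there are only finitely many superspecial points. By (\ref{val}),
\[\nu(u)\leq\nu(u_2)=\tau\,\nu(I)<\infty.\]
On the other hand, the minimality of $\tau$ means that $u$ satisfies the hypothesis of Lemma~\ref{two} at $x$. That lemma gives $\nu(u)>\tau\nu(I)$, a contradiction.
\end{proof}

\subsection{The formal subgroup}

\begin{prop}\label{tower}
There is a chain $0=G_0\subset G_1=G_L\subset G_2\subset\cdots$ of finite flat subgroups of $A$, each defined over a finite purely inseparable cover of $X$, with the following properties.
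\begin{enumerate}
\item[(a)] The fibers of $G_{n+1}/G_n$ are isomorphic to $\alpha_p$.
\item[(b)] The map $\fg\to\on{Lie}(A/G_n)$ is the inclusion of a subbundle with numerically trivial quotient.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $G_n$ has been constructed, and let $\fb=\on{Lie}(A/G_n)$. The $p$-th power map $\psi$ of $\fb$ extends $\varphi$. It has generic rank two, because the generic fiber is not ordinary. So its image lies in $\fg$.

By Proposition~\ref{key}, $\ker\psi$ is a complement to $\fg^{(p)}$. After a base change by Frobenius it becomes a line subbundle $L_n\subset\fb$, complementary to $\fg$ and with zero $p$-th power map. Let $G_{n+1}$ be the preimage of $G_{L_n}$.

On each fiber, the kernel of $\fb\to\on{Lie}(A/G_{n+1})$ is $L_n$. So $\fg$ is again a subbundle. As $L_n\equiv0$, formula (\ref{quot}) shows that the new quotient is numerically trivial.
\end{proof}

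At a closed point $w\in X$, each $G_{n,w}$ with $n\geq1$ has Lie algebra $L_w$. So their union is a formal subgroup $\cG_w$ of dimension one. For $w\in\Gamma$ it is a $p$-divisible subgroup of a group of slope $1/2$. It then has height two, and $\cG_w[p^n]=G_{2n,w}$.

The Dieudonn\'e module of $\cG_w^t$ modulo $p$ is an $F$-stable plane in $H_w$ which maps onto $L_w$. It contains $F(L_w^{(p)})=K_w$. Since $h(w)\neq0$, the symplectic form is non-degenerate on this plane. So the polarization restricts to a principal one on $\cG_w$, and there is a self-adjoint projector
\[e_w\in\on{End}(A_w[p^\infty])\qquad\text{with image }\cG_w\qquad(w\in\Gamma).\]

\section{Monodromy and the Proof of Theorem I}\label{mono}

Let $X$ be a split threefold. Let $A_{\overline\eta}$ be the geometric generic fiber of $A$ over $X$, and write $\on{End}^0=\on{End}\otimes\QQ$.

\begin{prop}\label{endo}
The algebra $\on{End}^0(A_{\overline\eta})$ contains a non-scalar element fixed by the Rosati involution.
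\end{prop}

\begin{proof}
By Proposition~\ref{curve}, we can cover each component of $\Gamma$ by a smooth complete curve $C$ which carries an isogeny $\rho:A_C\to B\times C$ of $p$-power degree. For $t,t'\in C$ we call $\rho_{t'}^{-1}\rho_t:A_t\to A_{t'}$ a {\it transport}. Fix $x\in\Gamma$. The composites of transports along chains from $x$ to itself form a group $\Phi\subset\on{End}^0(A_x)^\times$.

We first show that $\Phi$ commutes with $e_x$. Over a purely inseparable cover of $C$, the Weil pairing is perfect on $G_{2n}\subset A[p^n]$. So the projectors $e_t$ modulo $p^n$ come from an endomorphism of $A[p^n]$ over that cover. Choose $c$ such that $p^c\rho^{-1}$ is an isogeny. Then $t\mapsto\rho_t\,e_t\,(p^c\rho_t^{-1})$ is a morphism from a complete connected curve to the affine scheme $\on{End}(B[p^n])$. It is constant for every $n$. Hence transports respect the projectors.

Next let $\ell\neq p$ be a prime. We show that the image of $\pi_1(X,x)$ in $\on{Aut}A_x[\ell^n]$ lies in the image of $\Phi$. Consider the finite \'etale $X$-scheme of isomorphisms $A_x[\ell^n]\to A_w[\ell^n]$, and let $X_n$ be its component through the identity. This is a split threefold. By Proposition~\ref{curve}, the preimage $\Gamma_n\subset X_n$ of $\Gamma$ is connected.

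Over each curve $C$ the cover is trivial, and its sections are given by transport. So the points of $\Gamma_n$ which can be reached from the identity by transports form a closed set, and so do the remaining points. Thus every point of $\Gamma_n$ can be reached. Applied to the fiber over $x$, this gives the assertion.

The Rosati-symmetric elements of $\on{End}^0(A_x)$ which commute with $\Phi$ form a $\QQ$-vector space. Since $A_x$ is supersingular, $\on{End}^0(A_x)\otimes\QQ_p=\on{End}^0(A_x[p^\infty])$. So the $\QQ_p$-span of this space contains $1$ and $e_x$, and the space contains a non-scalar element $\gamma$.

On the $\ell$-adic Tate module, $\gamma$ commutes with $\pi_1(X,x)$. Descend everything to a finite field over which $x$ and $\gamma$ are defined. Then $\gamma$ also commutes with the Frobenius element at $x$, hence with the whole arithmetic monodromy group. By Zarhin's theorem \cite{Za}, over a finitely generated field of odd characteristic the commutant of the Galois action is $\on{End}^0\otimes\QQ_\ell$. This identification respects adjoints, and the proposition follows.
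\end{proof}

\begin{proof}[Proof of Theorem I]
By Proposition~\ref{dich}, it suffices to derive a contradiction from the existence of a split threefold $X$. We use two properties of $A_{\overline\eta}$.

First, it has good reduction at every valuation trivial on $k$, since $X$ is complete.

Second, it is not isogenous to an abelian variety defined over a subfield of transcendence degree at most two. Otherwise a general point of $X$ would lie on a complete curve whose fibers are all isogenous. That curve would have constant $p$-rank two, and so it would miss the ample divisor $\Sigma$.

By Proposition~\ref{endo}, either $A_{\overline\eta}$ is not simple, or it has multiplication by a totally real field $\mathbb K\neq\QQ$ fixed by the Rosati involution. In the second case $[\mathbb K:\QQ]$ divides $3$, so $\mathbb K$ is cubic.

\smallskip\noindent{\it Case 1.} Suppose $A_{\overline\eta}$ is isogenous to the product of an elliptic curve and a principally polarized surface. By the first property, the $j$-invariant of the curve lies in $k$. By the second, the surface is then the generic point of $\cA_2$. But $\cA_2$ is not complete, and this contradicts the first property.

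\smallskip\noindent{\it Case 2.} Suppose $A_{\overline\eta}$ is isogenous to a variety $B$ with an action of $\cO_{\mathbb K}$. For $\mathfrak p\mid p$, the group $B[\mathfrak p^\infty]$ has height $2[\mathbb K_{\mathfrak p}:\QQ_p]$ and is isogenous to its dual. The heights of its \'etale, multiplicative and local-local parts are multiples of $[\mathbb K_{\mathfrak p}:\QQ_p]$. Since the $p$-rank of $B$ is two, either this group is ordinary, or it has height two and $\mathbb K_{\mathfrak p}=\QQ_p$.

It follows that $\on{Lie}B$ is free of rank one over $\cO_{\mathbb K}\otimes\overline{k(X)}$. So $B$ is a point of one of Rapoport's Hilbert--Blumenthal moduli spaces. In characteristic $p$ each of these is irreducible of dimension three, and its generic point has toric reduction at the cusps \cite{Ra,DP}. By the second property, $B$ is this generic point. This again contradicts the first property.
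\end{proof}

\section{Further Questions}\label{further}

\subsection{The ordinary locus}
A complete threefold which meets the ordinary locus does not lift to $\cN$, so our argument does not apply to it. In view of \cite{KS} we expect that there is none. If so, Theorem II describes all complete threefolds in $\cA_3$.

\subsection{Characteristic two}
Lemma~\ref{three} is false for $p=2$. The generic alternating $3\times3$ matrix is then symmetric, and has rank two away from the origin. We do not know whether this germ occurs on a complete threefold.

\subsection{Higher genus}
The threefolds of Proposition~\ref{cover} exist because the boundary of $Z$ is finite. For $g\geq4$, the analogous locus of $p$-rank at most one has a boundary of positive dimension, which every hypersurface meets. So the construction gives no exception to Oort's conjecture in higher genus.

\end{document}
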